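\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\vbf}{\mathbf{v}}
\newcommand{\wbf}{\mathbf{w}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\fin}{f^{\mathrm{in}}}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theo*}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}

\begin{document}

\title[Non-uniqueness of smooth multiphasic flows]{Non-uniqueness of smooth solutions in the multiphasic formulation of the incompressible Euler equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

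\begin{abstract}
We consider the initial value problem for Brenier's multiphasic Euler system, the geodesic equation of the relaxed least action principle for ideal fluids. On the torus of dimension at least two, we construct two distinct $C^\infty$ solutions which coincide for negative times. Both minimize the action, so smooth shortest paths can branch. The construction also gives positive Schwartz data with two smooth solutions for the kinetic Euler equation and for the Vlasov--Benney equation. It relies on an infinite cascade of plasma echoes, in a medium that is transparent to fast spatial oscillations of the pressure.
\end{abstract}

\maketitle

\section{Introduction and statement of the main result}

In Arnold's description \cite{Arnold}, an ideal incompressible fluid follows a geodesic of the group of volume-preserving diffeomorphisms. Shortest paths in this group need not exist \cite{Shnirelman}. Brenier \cite{Brenier89,Brenier99} restored their existence by letting the fluid split into phases which pass through each other. Given a probability space of labels $(\mathfrak A,\theta)$, the densities $\rho^\alpha$ and the velocities $\vbf^\alpha$ of the phases formally satisfy
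\begin{equation}\label{eq:multi}
\partial_t\rho^\alpha+\nabla\cdot(\rho^\alpha\vbf^\alpha)=0,\qquad
\partial_t\vbf^\alpha+\vbf^\alpha\cdot\nabla\vbf^\alpha=-\nabla p,\qquad
\int_{\mathfrak A}\rho^\alpha\dd\theta(\alpha)=1 .
\end{equation}
We work on the torus $\T^d$. The second equation is the optimality condition for the action
\begin{equation}\label{eq:action}
\int_{\mathfrak A}\int_{-1}^1\int_{\T^d}\frac12|\vbf^\alpha|^2\rho^\alpha\dd x\dd t\dd\theta(\alpha)
\end{equation}
under the two other equations. One prescribes the endpoints $\rho^\alpha_{\pm1}$ and the \emph{fluxes} $\int_{-1}^1\int\rho^\alpha\vbf^\alpha\dd x\dd t$. In a convex domain the fluxes are determined by the endpoints; on the torus they record how the phases wind.

As a boundary value problem, this model behaves well. Minimizers exist and their pressure gradient is unique \cite{Brenier93,Brenier99,AF}. Moreover, Brenier \cite{Brenier03} conjectured that the averaged entropy
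\[
H(t):=\int_{\mathfrak A}\int\rho^\alpha_t\ln\rho^\alpha_t\dd x\dd\theta(\alpha)
\]
is convex in time, and Lavenant \cite{Lavenant} proved it in convex domains for the minimizer of least total entropy; see also \cite{BM}. These results use both endpoints. They do not tell whether \eqref{eq:multi} is a law of motion, that is, whether the present state of the fluid determines its future. With a single phase this is true for smooth solutions, by an elementary energy estimate.

\bigskip

The initial value problem is often studied in kinetic form. The distribution $f(t,x,v)$ of positions and velocities of all the phases solves
\begin{equation}\label{eq:kin}
\partial_tf+v\cdot\nabla_xf-\nabla p\cdot\nabla_vf=0,\qquad \int_{\R^d}f\dd v=1+\kappa p,
\end{equation}
with $\kappa=0$. This is the kinetic Euler equation. For $\kappa=1$ one gets the Vlasov--Benney equation. The two equations are also the quasineutral limits of the Vlasov--Poisson system, for electrons and for ions respectively.

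Local solutions are known for data analytic in $x$ \cite{Grenier}, and Han-Kwan and Rousset \cite{HKR} proved that the Vlasov--Benney equation is well posed in Sobolev spaces under a Penrose stability condition. Near unstable profiles, the solution cannot depend in a H\"older continuous way on the data \cite{HKN,Baradat}; see also \cite{BN}. This ill-posedness says that close data separate quickly. It is compatible with uniqueness, as the Cauchy problem for the Laplace equation shows. Extending the Ebin--Marsden theory to \eqref{eq:multi} is listed as an open problem in \cite[Section 6]{IK}, and to our knowledge it was not known whether smooth solutions are unique. We show that they are not. Our two results read informally as follows.

\begin{theo*}
Let $d\geqslant2$. For the kinetic Euler equation and for the Vlasov--Benney equation, there is a positive initial datum in the Schwartz class which has two distinct $C^\infty$ solutions. Both stay in the Schwartz class.
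\end{theo*}

\begin{theo*}
Let $d\geqslant2$. There are two distinct $C^\infty$ solutions of \eqref{eq:multi} on $[-1,1]\times\T^d$ which coincide for $t\leqslant0$. Each of them is the unique minimizer of the action for its own endpoints and fluxes. The entropy is constant along the first one. Along the second one, it is constant until $t=0$ and strictly increasing afterwards.
\end{theo*}

\noindent The exact statements are Theorems \ref{theo:kin} and \ref{theo:multi}. No external force is applied. The first solution has zero pressure. When $d=2$, the pressure of the second one can be prescribed, up to a small multiplicative constant, outside an arbitrarily short initial time interval. The datum, which depends on this choice, can be taken uniformly close to any Schwartz velocity profile.

Let us also indicate the limits of these results. The data are special, and they violate the Penrose condition. The construction needs two space dimensions, and velocities which are unbounded (with all moments finite). Fast phases wind around the torus, which is why the fluxes have to be prescribed. We make no claim about bounded velocities, finitely many phases or bounded domains.

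\bigskip

The proof starts from the remark that \eqref{eq:kin} is linear in $f$ once $p$ is given. Let $R_pf(t,x)$ be the density at time $t$ produced by the initial datum $f$ in the potential $p$. For $\kappa=0$, we look for one $f$ and a non-zero $p$, vanishing for $t\leqslant0$, such that $R_0f=R_pf=1$.

Suppose that $R_0f=1$, that $p=0$ for $t\leqslant T$, and that $R_pf-1$ has size $\delta$. We first add to $f$ a correction $g$ of size $\delta$ which cancels this defect. This spoils the first equation by $R_0g$. To repair it, we add to $p$ a \emph{pulse}: a wave of high spatial frequency and of amplitude $A=\delta^{3/4}$, acting before time $T$. To first order, the pulse changes a datum $b$ into $b+\Lc b$, with $\Lc$ linear. If $b$ oscillates at nearly the frequency of the pulse, then $b$ may carry no density while $\Lc b$ carries a density of low frequency. This is a plasma echo. In two dimensions we can choose $b$, of size $\delta/A=\delta^{1/4}$, so that the echo is exactly $R_0g$. The increment $g+b-\Lc b$ is then invisible to the first solution, whereas the second one sees it as $g$.

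The difficulty is that the pulse also acts on $f$ itself. One expects a response of size $A$, much worse than $\delta$. We keep $f$ in a class of \emph{transparent} data, for which the linear response is smaller than any power of the wavelength. The new defect is then essentially $A^2=\delta^{3/2}$. The pulses accumulate at $t=0$, and the scheme converges in $C^\infty$.

\bigskip

Several ingredients have a history. Infinite sequences of waves accumulating at the initial time underlie the counterexamples of Pli\'s \cite{Plis} and Cohen for linear equations with smooth coefficients. M\'etivier \cite{Metivier} obtained nonlinear counterexamples by encoding such coefficients in the data of suitably designed systems. Plasma echoes were discovered in \cite{GOM}; see \cite{MV,Bedrossian} for chains of echoes in Landau damping. Our construction of $g$ uses a gain by integration in time and velocity which is close to the averaging estimate of \cite{HKR}, and the iteration is of Nash--Moser type. Non-uniqueness has recently been obtained at low regularity for the Vlasov--Poisson system \cite{Iacobelli,VP3} and, through cascades of scales, for the planar Euler equation \cite{Choi,HQSZ}. For those equations smooth solutions are unique.

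\bigskip

Section \ref{sec:prelim} contains the notations, estimates on characteristics, the notion of transparency and the precise statements. Section \ref{sec:step} carries out one step of the cascade and is the heart of the proof. In Section \ref{sec:limit} we choose the parameters and pass to the limit. Section \ref{sec:multi} translates the result into the multiphasic formulation.

\section{Notations, preliminary results and statement of the problem}\label{sec:prelim}

The torus $\T^d=(\R/2\pi\Z)^d$ carries its normalized Lebesgue measure. We fix $\kappa\geqslant0$ and, unless otherwise stated, $d=2$. We write $\jap v=(1+|v|^2)^{1/2}$ and $a\wedge b=a_1b_2-a_2b_1$. For $f$ in the Schwartz space $\Sch$ of $\T^2\times\R^2$,
\[
\hat f(l,\eta):=\iint f(x,v)e^{-i(l\cdot x+\eta\cdot v)}\dd x\dd v,\qquad (l,\eta)\in\Z^2\times\R^2 .
\]

Our estimates involve a large parameter $\mu$ and a parameter $\delta\in(0,1]$. An inequality containing free integers $j,m$ or a multi-index $\beta$ is asserted for all their values. The constant in $\lesssim$ may depend on these indices, on $\kappa$ and on the constants in the hypotheses, but not on $\mu$ or $\delta$. The symbol $\mu^\sharp$ denotes a power of $\mu$ with an \emph{absolute} exponent. This exponent may change from line to line, but it does not depend on $j,m,\beta$. A quantity is \emph{negligible} if its absolute value is $\lesssim\mu^{-m}$ for all $m$.

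For $\mu\leqslant\Lambda\leqslant\mu^2$, we write $g=O_\Lambda(\delta)$ if
\begin{equation}\label{eq:O}
|\partial^\beta_{x,v}g|\lesssim\mu^\sharp\delta\,\Lambda^{|\beta|}\big(1+|v|/\Lambda^{20}\big)^{-j}.
\end{equation}
The Fourier transform exchanges derivatives and weights, so this is equivalent to
\begin{equation}\label{eq:Ohat}
|\partial_\eta^\beta\hat g|\lesssim\mu^\sharp\delta\,\Lambda^{20|\beta|}\big(1+(|l|+|\eta|)/\Lambda\big)^{-j}.
\end{equation}

\subsection{Characteristics and densities}

Let $\varepsilon_0$ be a small absolute constant, fixed by Lemmas \ref{lm:char} and \ref{lm:inv}.

\begin{defi}
A \emph{potential of scale $\Lambda$} is a real function $p\in C^\infty_c(\R\times\T^2)$ with zero spatial mean, which vanishes for $t\leqslant0$ and satisfies $\|p\|_{C^{10}}\leqslant\varepsilon_0$ and $\|p\|_{C^{m+2}}\lesssim\Lambda^m$.
\end{defi}

Consider the solution of $\ddot X=-\nabla p$ with position $x$ and velocity $v$ at time $t$. We denote by $X$ and $V$ its position (lifted to $\R^2$) and its velocity at time $t+r$, and we write $X=x+rU$. The solution of the linear Vlasov equation with potential $p$ and datum $f$ at time $0$ is $f(X,V)|_{r=-t}$. Its density is
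\[
R_pf(t,x):=\int_{\R^2}f(X,V)|_{r=-t}\dd v .
\]
For $|t|\leqslant2$ we have $|R_pf|\lesssim\sup\jap v^3|f|$. For $p=0$,
\begin{equation}\label{eq:R0}
R_0f(t,x)=\sum_l\hat f(l,tl)e^{il\cdot x}.
\end{equation}

\begin{lm}\label{lm:char}
Let $p$ be a potential of scale $\Lambda$, let $|r|\leqslant6$ be fixed, and let $W$ be $U$ or $V$. Then $v\mapsto W$ is a diffeomorphism of $\R^2$; call $w\mapsto Z_W(t,x,w)$ its inverse. The functions $W-v$ of $(t,x,v)$ and $Z_W-w$ of $(t,x,w)$ are bounded in $C^8$ by an absolute multiple of $\varepsilon_0$. Their derivatives of order $m\geqslant1$ are $\lesssim\Lambda^{m-1}$. These bounds are uniform in $r$.
\end{lm}

\begin{proof}
We have
\[
V-v=-r\int_0^1\nabla p(t+sr,X(sr))\dd s,\qquad U-v=-r\int_0^1(1-s)\nabla p(t+sr,X(sr))\dd s .
\]
The first derivatives of $X$ are bounded by Gr\"onwall's lemma. A derivative of order $m$ of $\nabla p(t+r,X)$ is a sum of products of a derivative of order $k\geqslant 1$ of $\nabla p$ with $k$ derivatives of $(t,X)$, of total order $m$. By induction, the terms with $k\geqslant2$ are $\lesssim\Lambda^{k-1}\Lambda^{m-k}$, and Gr\"onwall's lemma takes care of $k=1$. For $m\leqslant8$ the same argument gives the bound by $\varepsilon_0$. Hence $v\mapsto W$ is a $C^1$-small perturbation of the identity. The bounds on $Z_W$ follow in the same way by differentiating $W(t,x,Z_W)=w$.
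\end{proof}

\subsection{Oscillating data}

Data which oscillate in $v$ carry almost no density. Neither do data which oscillate in $x$, away from the time at which they focus.

\begin{lm}\label{lm:osc}
Let $p$ be a potential of scale $\Lambda$, let $|\partial^\beta_{x,v}B|\lesssim\Lambda^{|\beta|}\jap v^{-3}$, and let $t\in[0,2]$.
\begin{itemize}
\item[(a)] For $\eta\neq0$, we have $|R_p[e^{i\eta\cdot v}B](t,x)|\lesssim(\Lambda/|\eta|)^m$.
\item[(b)] If $l\in\Z^2\setminus\{0\}$, $0\leqslant s<t$ and $p=0$ on $[0,s]$, then $|R_p[e^{il\cdot(x+sv)}B](t,x)|\lesssim\big(\Lambda/((t-s)|l|)\big)^m$.
\end{itemize}
\end{lm}

\begin{proof}
For (a), take $w=V|_{r=-t}$ as variable of integration, so that the phase is $\eta\cdot w$. For (b), the quantity $x+sv$ evaluated at time $0$ is the position of the particle at time $s$. With $w=U|_{r=s-t}$, the phase is thus $l\cdot x+(s-t)l\cdot w$. In both cases, Lemma \ref{lm:char} shows that the derivatives of order $m$ of the amplitude, Jacobian included, are $\lesssim\Lambda^m\jap w^{-3}$. We integrate by parts $m$ times.
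\end{proof}

To apply this lemma, note that any $g=O_\Lambda(1)$ can be written as
\begin{equation}\label{eq:super}
g=\sum_l\int\tilde g(l,\eta)\,e^{i(l\cdot x+\eta\cdot v)}\jap v^{-4}\dd\eta,\qquad \operatorname{supp}\tilde g\subset\operatorname{supp}\hat g,\qquad \|\tilde g\|_{L^1}\lesssim\mu^\sharp .
\end{equation}
It suffices to take $\tilde g=(2\pi)^{-2}(1-\Delta_\eta)^2\hat g$.

\subsection{Transparent data}

The pulses will oscillate in the directions
\[
\E:=\{\pm e_1,\pm e_2\},\qquad e_1=(1,0),\quad e_2=(1,1).
\]

\begin{defi}\label{def:transp}
A function $h\in\Sch$ is \emph{transparent} if $R_0h=0$ for all $t\in\R$ and if
\[
\int_0^\infty\sigma^j\hat h(l,tl+\sigma e)\dd\sigma=0\qquad\text{for all }l\in\Z^2,\ t\in\R,\ e\in\E,\ j\geqslant1 .
\]
A \emph{background} is a Schwartz probability density $\bar f$ on $\R^2$ such that, for all $e\in\E$,
\[
|e|^2\int_0^\infty\sigma^j\hat{\bar f}(\sigma e)\dd\sigma=\begin{cases}-\kappa&\text{if }j=1,\\0&\text{if }j\geqslant2.\end{cases}
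\]
\end{defi}

\noindent For a background, the dispersion function $z\mapsto\kappa+|e|^2\int_0^\infty e^{-z\sigma}\sigma\hat{\bar f}(\sigma e)\dd\sigma$ vanishes to infinite order at $z=0$. The Penrose condition would forbid any zero with $\operatorname{Re}z\geqslant0$.

We fix a real Schwartz function $\Theta$ on $\R$, supported in $[1,\infty)$, with $\int\Theta=1$ and $\int\sigma^j\Theta=0$ for all $j\geqslant1$. A continuous rapidly decreasing function $\psi$ on $[1,\infty)$ with these moments is given in \cite[Chapter VI, \S3.2, Lemma 1]{Stein}, and one can take $\Theta(\sigma)=\int\psi(y)\phi(\sigma/y)\dd y/y$ with $\phi\in C_c^\infty(1,2)$ of integral $1$. Let $\Theta_L(\sigma)=L^{-1}\Theta(\sigma/L)$. If $u$ is rapidly decreasing and supported in $[0,\infty)$, then
\begin{equation}\label{eq:moments}
\Theta_L*u\text{ is supported in }[L,\infty)\text{ and has the same moments as }u .
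\end{equation}
We also fix an even real function $\vartheta\in C_c^\infty(-1,1)$ equal to $1$ near $0$.

The next lemma provides backgrounds. Their tails can be adjusted at the very end of the proof, which is how we shall get a positive datum.

\begin{lm}\label{lm:back}
Let $M$ be a Schwartz probability density on $\R^2$ and $\tau>0$. There are constants $c>0$ and $(C_\beta)$ with the following property. For every rapidly decreasing function $\Psi$ with $0\leqslant\Psi\leqslant c\jap v^{-3}$, there is a background $\bar f>\Psi$ such that $|\bar f-M|\leqslant\tau\jap v^{-3}$ and
\begin{equation}\label{eq:back}
|\partial^\beta\bar f|\leqslant C_\beta\jap v^{-3}.
\end{equation}
\end{lm}

\begin{proof}
Consider the functions $G=\sum_{i\geqslant0}c_i\exp(-|v|^2/4^i)$, where $c_0=1$, $0\leqslant c_i\leqslant8^{-i}$, and $c_i$ decays faster than any power of $2^{-i}$. They are positive Schwartz functions with $\pi\leqslant\int G\leqslant2\pi$, and they satisfy bounds of the form \eqref{eq:back} uniformly. Any rapidly decreasing $\Psi'$ with $0\leqslant\Psi'\leqslant\jap v^{-3}/24$ is strictly below one of them: take $c_i=3\sup\{\Psi'(v):2^{i-1}<|v|\leqslant2^i\}$ for $i\geqslant1$. All constants below are independent of $G$.

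Put $M_1=(1-s)M+sG/\int G$, with $s\in(0,1)$ so small that $|M_1-M|\leqslant\frac\tau2\jap v^{-3}$. For $L\geqslant2$ and $e\in\E$, let
\[
\phi_e(\sigma)=\sigma\hat M_1(\sigma e)\mathbf 1_{\sigma>0},\qquad
u_e=-\frac1\sigma\Big(\Theta_L*\phi_e+\frac\kappa{|e|^2}\Theta_L\Big),\qquad
\hat M_2(\eta)=\sum_{e\in\E}u_e\Big(\frac{\eta\cdot e}{|e|^2}\Big)\vartheta(\eta\wedge e).
\]
Then $M_2$ is real, $\int M_2=0$, and $\hat M_2(\sigma e)=u_e(\sigma)$ for $\sigma>0$. By \eqref{eq:moments}, $\bar f=M_1+M_2$ satisfies the identities of Definition \ref{def:transp}.

The function $u_e$ is supported in $[L,\infty)$, so $\|u_e^{(j)}\|_{L^1}\lesssim1/L$. Hence $|M_2|\leqslant\Psi_0/L$ for a fixed rapidly decreasing function $\Psi_0$. Take $c=\min(\tau/2,s/(96\pi))$, and fix $L$ such that $\Psi_0/L\leqslant c\jap v^{-3}$. Each moment of $|\phi_e|$ is bounded independently of $G$. Thus $M_2$ stays in a bounded subset of the Schwartz space, and \eqref{eq:back} follows. Finally, given $\Psi$, we choose $G>2\pi(\Psi+\Psi_0/L)/s$. Then $\bar f>\Psi$.
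\end{proof}

\subsection{Statement of the results}

\begin{theo}\label{theo:kin}
Let $\kappa\geqslant0$, let $M$ be a Schwartz probability density on $\R^2$, and let $Q\in C_c^\infty((0,\infty)\times\T^2)$ be real with zero spatial mean. Let $N\geqslant 0$ be an integer and $\tau\in(0,1)$. There exist $\varepsilon>0$, a positive Schwartz probability density $\bar f$ on $\R^2$, a positive function $\fin\in\Sch$, and $p\in C_c^\infty(\R\times\T^2)$ with zero spatial mean, such that:
\begin{itemize}
\item[(i)] $R_0\fin=1$ for all $t$, and $R_p\fin=1+\kappa p$ for $t\leqslant1$;
\item[(ii)] $p=0$ for $t\leqslant0$, $p=\varepsilon Q$ for $t\geqslant\tau$, and there is no $t>0$ such that $\nabla p=0$ on $(0,t)\times\T^2$;
\item[(iii)] $\|p\|_{C^N}\leqslant\tau$ and $|\bar f-M|\leqslant\tau\jap v^{-3}$;
\item[(iv)] $\sup_v\|\fin(\cdot,v)/\bar f(v)-1\|_{C^m(\T^2)}$ is finite for all $m$, and at most $\tau$ for $m=N$.
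\end{itemize}
\end{theo}

\noindent By (i), transporting $\fin$ with the potentials $0$ and $p$ gives two smooth solutions of \eqref{eq:kin} on $(-\infty,1]$, with values in $\Sch$. They differ on every interval $(0,t)$. Otherwise $\nabla p\cdot\nabla_vf=0$ there, and integrating against $v$ gives $\nabla p=0$. In dimension $d\geqslant3$, one multiplies both solutions by a Gaussian in $(v_3,\dots,v_d)$.

\begin{theo}\label{theo:multi}
Let $d\geqslant2$. There are a probability measure $\theta$ on $\mathfrak A=\R^d$, with Schwartz density, and two solutions of \eqref{eq:multi} on $[-1,1]\times\T^d$, such that:
\begin{itemize}
\item[(i)] both are $C^\infty$ in $(t,x,\alpha)$ with $1/2\leqslant\rho^\alpha\leqslant2$, and $\rho^\alpha_t$, $\vbf^\alpha_t-\alpha$ are bounded in every $C^m(\T^d)$, uniformly in $(t,\alpha)$;
\item[(ii)] they coincide for $t\leqslant0$;
\item[(iii)] each is the unique minimizer of \eqref{eq:action} among incompressible multiphasic flows with the same endpoints and fluxes;
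\item[(iv)] $H$ is constant for the first one, and strictly increasing on $[0,1]$ for the second one.
\end{itemize}
\end{theo}

\section{Analysis of one step of the cascade}\label{sec:step}

In this section $\bar f$ is a background, which enters the estimates only through \eqref{eq:back}. We set
\[
T=\mu^{-0.01},\qquad\nu=\mu^{1.1},\qquad\bar\nu=\mu^{1.2},\qquad\lambda=\lceil\mu^{1.3}\rceil,\qquad\mu_+=\mu^{1.4},\qquad A=\delta^{3/4}.
\]

\begin{defi}
A pair $(f,p)$ of real functions is an \emph{approximate solution} with parameters $(\mu,\delta)$ if:
\begin{itemize}
\item[(A1)] $p$ is a potential of scale $\mu$ which vanishes for $t\leqslant T$;
\item[(A2)] $f-\bar f$ is transparent, and $|\partial^\beta(f-\bar f)|\lesssim\mu^{|\beta|}(1+|v|/\mu^{20})^{-j}$;
\item[(A3)] the defect $D:=R_pf-1-\kappa p$ satisfies $|D|\leqslant\delta$ for $t\leqslant1+T$.
\end{itemize}
\end{defi}

Fix non-zero real functions $a^1\in C_c^\infty(\frac1{16},\frac2{16})$ and $a^2\in C_c^\infty(\frac3{16},\frac4{16})$. For $k=\pm\lambda e_i$, put $a_k(t)=a^i(t/T)$. The pulse is
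\begin{equation}\label{eq:pulse}
P(t,x):=A\sum_{k\in\lambda\E}a_k(t)e^{ik\cdot x}.
\end{equation}
It is real, it depends only on $\mu$ and $\delta$, and it acts in the two directions at different times. This section is devoted to the following statement.

\begin{prop}\label{prop:step}
Let $(f,p)$ be an approximate solution, with $\mu$ larger than an absolute constant. Assume that $p+P$ is a potential of scale $\lambda$. Then there is a real transparent function $h$ such that
\begin{gather}
h=O_{\mu_+}(\delta^{1/4}),\label{eq:h}\\
|R_{p+P}(f+h)-1-\kappa(p+P)|\lesssim\mu^\sharp\delta^{3/2}+\mu^{-m}\qquad\text{for }t\leqslant1+T/2 .\label{eq:new}
\end{gather}
The constants in \eqref{eq:h} do not depend on those in {\rm(A2)}.
\end{prop}

\subsection{Cancelling the defect}

For one given potential, any density with zero mean is produced by some initial datum. We use Fourier series in $(t,x)\in(-\pi,\pi)\times\T^2$, with frequencies $\zeta=(\omega,\xi)\in\Z\times\Z^2$, and we write $E_\zeta=e^{i(\omega t+\xi\cdot x)}$.

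\begin{lm}\label{lm:inv}
Let $p$ be a potential of scale $\mu$. Let $D^*\in C_c^\infty((-\pi,\pi)\times\T^2)$ be real, with zero spatial mean and $|\partial_t^j\partial_x^\beta D^*|\lesssim\mu^\sharp\delta\nu^{20j+|\beta|}$. Then there is a real function $g^*=O_\nu(\delta)$ with $R_pg^*=D^*$ for $|t|\leqslant3/2$.
\end{lm}

\begin{proof}
Let $F$ be a radial Schwartz function on $\R^2$ such that $\hat F$ is supported in the unit disc and has integral $1$ on each line through the origin. Let $\chi\in C_c^\infty(-4,4)$ be equal to $1$ on $[-3,3]$. For $\zeta=(\omega,\xi)$ with $\xi\neq0$, put $v_\zeta=-\omega\xi/|\xi|^2$ and
\[
g_\zeta(x,v):=|\xi|\int\chi(s)E_\zeta(s,X_s)F(V_s-v_\zeta)\dd s,
\]
where $(X_s,V_s)$ is the characteristic starting from $(x,v)$ at time $0$. By Liouville's theorem, $\iint g_\zeta=0$. By Lemma \ref{lm:char},
\begin{equation}\label{eq:gzeta}
|\partial^\beta g_\zeta|\lesssim|\xi|(|\xi|+\mu)^{|\beta|}\jap{v-v_\zeta}^{-j}.
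\end{equation}

Let $|t|\leqslant2$. To compute $R_pg_\zeta(t,x)$, we write $s=t+r$ and use $u=U-v_\zeta$ as variable of integration. Since $\xi\cdot v_\zeta=-\omega$,
\[
R_pg_\zeta=E_\zeta\,|\xi|\int\chi(t+r)\int e^{ir\xi\cdot u}G\dd u\dd r,\qquad G=F(u+V-U)\det\frac{\partial v}{\partial u}.
\]
If $G$ is replaced by $F(u)$, the factor multiplying $E_\zeta$ is exactly $1$. By Lemma \ref{lm:char}, the derivatives of $G-F(u)$ in $(t,x,u)$ of order at most $6$ are bounded by $C\varepsilon_0\jap u^{-3}$, with $C$ absolute. Those of order $m$ are $\lesssim\mu^m\jap u^{-3}$. Both bounds are uniform in $\zeta$. Two integrations by parts in $u$ produce the factor $(1+r^2|\xi|^2)^{-1}$, whose integral in $r$ is $\pi/|\xi|$. Therefore
\[
R_pg_\zeta=E_\zeta(1+\sigma_\zeta),\qquad\|\sigma_\zeta\|_{C^4}\leqslant C\varepsilon_0,\qquad\|\sigma_\zeta\|_{C^m}\lesssim\mu^{m+2}.
\]

Take $\chi_0\in C_c^\infty(-2,2)$ equal to $1$ on $[-3/2,3/2]$, and define a linear operator by $\mathcal KE_\zeta=\chi_0\sigma_\zeta E_\zeta$. This function has zero spatial mean, because $\iint g_\zeta=0$. For $c=\sum_{\xi\neq0}c_\zeta E_\zeta$, let
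\[
\|c\|_m=\sum w(\zeta)^m|c_\zeta|,\qquad w(\zeta)=1+|\omega|/\nu^{20}+|\xi|/\nu .
\]
In three variables, the $C^4$ norm controls the sum of the moduli of the Fourier coefficients. For $\varepsilon_0$ small this sum is at most $1/2$ for $\chi_0\sigma_\zeta$, so $\|\mathcal Kc\|_0\leqslant\frac12\|c\|_0$. Since $w(\zeta+\zeta')^m\leqslant\frac32w(\zeta)^m+C_m(|\zeta'|/\nu)^m$, we also have
\[
\|\mathcal Kc\|_m\leqslant\tfrac34\|c\|_m+C_m\mu^6\|c\|_0 .
\]
Hence $c=\sum_{n\geqslant0}(-\mathcal K)^nD^*$ converges in all these norms, and $\|c\|_m\lesssim\mu^6\|D^*\|_m\lesssim\mu^\sharp\delta$. The function $g^*=\operatorname{Re}\sum c_\zeta g_\zeta$ satisfies $R_pg^*=D^*$ for $|t|\leqslant3/2$. Finally $|v_\zeta|\leqslant|\omega|$, so the right-hand side of \eqref{eq:gzeta} is $\lesssim w(\zeta)^{1+|\beta|+j}\nu^{1+|\beta|}(1+|v|/\nu^{20})^{-j}$. This gives $g^*=O_\nu(\delta)$.
\end{proof}

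We apply this to a regularization of the defect.

\begin{lm}\label{lm:g}
There is a real function $g=O_\nu(\delta)$, with constants independent of those in {\rm(A2)}, such that $\hat g$ is supported in $\{|l|,|\eta|\leqslant\bar\nu\}$, $R_0g=0$ on $[0,T/2]$, and $D+R_pg$ is negligible on $[0,1+T/2]$.
\end{lm}

\begin{proof}
The defect has zero spatial mean. It vanishes for $t\leqslant T$, because $R_0f=1$. We claim that on $[0,2]$
\begin{equation}\label{eq:Dhigh}
|\partial_t^j\partial_x^\beta D|\lesssim\mu^\sharp\mu^{21j+|\beta|}.
\end{equation}
By Lemma \ref{lm:char}, the solution of the Vlasov equation with datum $f-\bar f$ satisfies the bounds of (A2) at each time. By the equation, each time derivative costs at most $\mu^{21}$. As for the background, $p$ vanishes for $t\leqslant0$, so $R_p\bar f=\int\bar f(V|_{r=-3})\dd v$ on $[0,2]$. Lemma \ref{lm:char} and \eqref{eq:back} show that each derivative of this function costs at most $\mu$. This proves \eqref{eq:Dhigh}.

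Let $\chi_1(t)$ be equal to $1$ for $t\leqslant1+T/2$ and to $0$ for $t\geqslant1+T$. Let $\chi_2(t)$ be equal to $1$ on $[T,3/2]$ and supported in $[T/2,2]$. We choose them with $j$-th derivatives $\lesssim T^{-j}$. Let $\Sigma$ be the partial Fourier sum of $\chi_1D$ over $|\omega|\leqslant\nu^{20}=\mu^{22}$, $|\xi|\leqslant\nu$, and put $D^*=-\chi_2\Sigma$. By \eqref{eq:Dhigh}, $D^*+\chi_1D$ is negligible. The coefficients of $\Sigma$ are bounded by $\delta$. So $D^*$ satisfies the hypothesis of Lemma \ref{lm:inv}, with constants that do not involve (A2).

Let $g^*$ be given by that lemma. On $[0,T/2]$ we have $R_0g^*=R_pg^*=0$. Define $\hat g=\vartheta(|l|/\bar\nu)\vartheta(|\eta|/\bar\nu)\widehat{g^*}$. By \eqref{eq:R0}, $R_0g$ still vanishes on $[0,T/2]$. By \eqref{eq:Ohat}, $g=O_\nu(\delta)$ and $\sup\jap v^3|g-g^*|$ is negligible.
\end{proof}

\subsection{The echo}

If $u(t,x,v)$ solves the Vlasov equation with potential $P$, then $F_t(x,v)=u(t,x+tv,v)$ solves $\partial_tF_t=\B_tF_t$, where
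\[
\B_s:=\nabla P(s,x+sv)\cdot(\nabla_v-s\nabla_x).
\]
We put $\Lc_t=\int_0^t\B_s\dd s$, and $\Lc=\Lc_t$ for $t\geqslant T/4$. In Fourier variables,
\begin{equation}\label{eq:B}
\widehat{\B_su}(l,\eta)=-A\sum_{k\in\lambda\E}a_k(s)\,k\cdot(\eta-sl)\,\hat u(l-k,\eta-sk).
\end{equation}

\begin{lm}\label{lm:echo}
Let $g$ be given by Lemma \ref{lm:g}. There is a real function $b=O_\lambda(\delta/A)$ such that:
\begin{itemize}
\item[(i)] $R_0b=0$ and $R_0\Lc b=R_0g$ for all $t\in\R$;
\item[(ii)] $R_0\B_sb=0$ for $t\in[0,T/2]$ and all $s$;
\item[(iii)] on the support of $\hat b$, we have $\lambda/2\leqslant|l|\leqslant2\lambda$, and $|\eta-sl|\leqslant2\bar\nu$ for some $s\in[0,T/4]$.
\end{itemize}
\end{lm}

\begin{proof}
The mode $\xi=0$ is absent from $R_0g$, since it is constant in time and vanishes at $t=0$. Let $\xi\in\Z^2$ with $0<|\xi|\leqslant\bar\nu$. The vectors $e_1$ and $e_2$ are neither parallel nor orthogonal, so we can choose $k=k(\xi)\in\lambda\E$ with $k\cdot\xi\neq0$ and $k\wedge\xi\neq0$. Let
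\[
\gamma_\xi(t):=-\frac{2\hat g(\xi,t\xi)}{A\|a_k\|_{L^2}^2\,k\cdot\xi}.
\]
This function vanishes if $t\in[0,T/2]$ or $|t\xi|\geqslant\bar\nu$. We define $b_\xi$, with the single spatial frequency $\xi-k$, by
\[
\hat b_\xi(\xi-k,\,t\xi-sk):=\gamma_\xi(t)\,a_k'(s),\qquad(t,s)\in\R^2 .
\]
Here we use that $(\xi,k)$ is a basis of the plane. As $|k\wedge\xi|\geqslant\lambda$, the coordinates $t$ and $s$ are linear functions of $\eta=t\xi-sk$ with bounded gradients. Each derivative in $\eta$ thus costs at most $\bar\nu\nu^{20}\leqslant\lambda^{20}$. Moreover $\eta-s(\xi-k)=(t-s)\xi$. Hence $b=\operatorname{Re}\sum_\xi b_\xi$ is $O_\lambda(\delta/A)$ and satisfies (iii).

By \eqref{eq:R0}, the only Fourier coefficient of $R_0b_\xi$ is $\gamma_\xi(t)a_k'(t)$, which is zero. By \eqref{eq:B}, $R_0\B_sb_\xi$ has one term for each $k'\in\lambda\E$. Its frequency is $l=\xi-k+k'$ and its coefficient is
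\[
-A(t-s)(k'\cdot l)\,a_{k'}(s)\,\hat b_\xi(\xi-k,\,tl-sk').
\]

If $k'=-k$, this contains the factor $\gamma_\xi(t)a_k(s)a_k'(2t-s)$. The last two functions can both be non-zero only if $t\in(0,T/4)$, and then $\gamma_\xi(t)=0$.

If $k'\neq\pm k$, a non-zero value requires $tl-sk'=t'\xi-s'k$, with $s\in\operatorname{supp}a_{k'}$, $s'\in\operatorname{supp}a_k$ and $|t'\xi|\leqslant\bar\nu$. This means that
\[
(s'-t)k+(t-s)k'=(t'-t)\xi .
\]
The right-hand side has norm at most $\bar\nu(1+|t|)$. Since $|s-s'|\geqslant T/16$, the left-hand side has norm $\gtrsim\lambda(|s'-t|+|t-s|)\gtrsim\lambda T(1+|t|)$. This is impossible for large $\mu$.

Only $k'=k$ remains, so that
\[
R_0\B_sb_\xi(t,x)=-A(k\cdot\xi)(t-s)a_k(s)a_k'(s)\gamma_\xi(t)e^{i\xi\cdot x}.
\]
This proves (ii). Since $\int(t-s)a_ka_k'\dd s=\frac12\|a_k\|_{L^2}^2$, integration in $s$ gives $R_0\Lc b_\xi=\hat g(\xi,t\xi)e^{i\xi\cdot x}$. All our operators are real, and (i) follows.
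\end{proof}

We now set
\[
h_0:=g+b-\Lc b .
\]
Then $R_0h_0=0$ for all $t\in\R$. By \eqref{eq:B}, $\Lc b=O_\lambda(\delta)$. Thus $h_0=O_\lambda(\delta^{1/4})$, and $\hat h_0$ is supported in $\{|l|,|\eta|\leqslant4\lambda\}$.

\subsection{Restoring and using transparency}

The increment $h_0$ would react to the pulses of the next steps. We compensate its moments with a function which oscillates fast in $v$.

\begin{lm}\label{lm:restore}
There is a real function $h_1=O_{\mu_+}(\delta^{1/4})$ such that $h_0+h_1$ is transparent and $\hat h_1$ is supported in $\{|l|\leqslant4\lambda,\ |\eta|\geqslant\mu_+/2\}$.
\end{lm}

\begin{proof}
Put $L=\mu_+$ and $S_e\phi(\eta)=\int\Theta_L(\sigma)\phi(\eta-\sigma e)\dd\sigma$. These operators commute. Fix $l$ with $|l|\leqslant4\lambda$. Let $n=l$ if $l\neq0$, and $n=(0,1)$ if $l=0$. The line $\R n$ bounds two open half-planes $\Pi$. Each of them contains either one element of $\E$, or two non-parallel ones. With $\phi_\Pi=\hat h_0(l,\cdot)\mathbf 1_\Pi$, we define
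\[
\hat h_1(l,\cdot):=\sum_\Pi\Big[\prod_{e\in\E\cap\Pi}(1-S_e)-1\Big]\phi_\Pi .
\]
The construction is symmetric under $(l,\eta)\mapsto(-l,-\eta)$, so $h_1$ is real. Each term is a superposition of translates of $\phi_\Pi$ by vectors of $\Pi$ of length at least $L$. This gives the claim on the support, and shows that $\hat h_1(l,\cdot)$ vanishes on $\R n$. In particular $R_0(h_0+h_1)=0$.

Although $\phi_\Pi$ is not smooth, $S_e\phi_\Pi$ is. Indeed, a derivative $n\cdot\nabla$ commutes with $\mathbf 1_\Pi$, falls on $\hat h_0$ and costs $\lambda^{21}$. A derivative $e\cdot\nabla$ falls on $\Theta_L$ and costs $1/L$. As $|n\wedge e|\geqslant1$, a unit vector is a combination of $n$ and $e$ with coefficients bounded by $2$ and $4\lambda$ respectively. Since $\lambda^{21}\lesssim L^{20}$ and $\Theta$ is a Schwartz function, we get
\[
|\partial^\beta S_e\phi_\Pi|\lesssim\mu^\sharp\delta^{1/4}L^{20|\beta|}(1+|\eta|/L)^{-j}.
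\]
A second operator $S_{e'}$ preserves these bounds. Thus $h_1=O_L(\delta^{1/4})$.

It remains to check the moments. Let $e\in\E$ and $t\in\R$. If $e$ belongs to a half-plane $\Pi$, so does the half-line $\{tl+\sigma e:\sigma>0\}$. On $\Pi$, the function $\hat h_0+\hat h_1$ has the form $(1-S_e)\phi$, with $\phi$ rapidly decreasing and zero outside $\Pi$. Its moments on the half-line vanish by \eqref{eq:moments}. Otherwise $l\neq0$ and $e$ is parallel to $l$. The half-line then lies in $\R l$, where $\hat h_0$ and $\hat h_1$ vanish.
\end{proof}

Transparency is used only in the next lemma.

\begin{lm}\label{lm:resp}
For $t\in[0,T]$, the function $R_0[\Lc_tf](t,\cdot)-\kappa P(t,\cdot)$ is negligible.
\end{lm}

\begin{proof}
By \eqref{eq:R0}, \eqref{eq:B} and the change of variable $\sigma=\lambda(t-s)$,
\[
R_0[\Lc_tf](t,x)=-A\sum_{e\in\E}\sum_l e^{i(l+\lambda e)\cdot x}\;e\cdot\Big(e+\frac l\lambda\Big)\int_0^\infty\sigma\,a_{\lambda e}\Big(t-\frac\sigma\lambda\Big)\hat f(l,tl+\sigma e)\dd\sigma .
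\]
Replace $a_{\lambda e}(t-\sigma/\lambda)$ by its Taylor polynomial of degree $m-1$ in $\sigma$. By Definition \ref{def:transp}, the result is exactly $\kappa P(t,x)$. The Taylor remainder is $\lesssim(\sigma/(\lambda T))^m$. By (A2) and \eqref{eq:back}, $|\hat f(l,tl+\sigma e)|\lesssim\mu^\sharp(1+(|l|+\sigma)/\mu)^{-j}$. The error is therefore $\lesssim\mu^\sharp(\mu/(\lambda T))^m$.
\end{proof}

\subsection{The new defect}

\begin{proof}[Proof of Proposition \ref{prop:step}]
We take $h=h_0+h_1$. It is transparent and satisfies \eqref{eq:h}. Its bounds come from those of $g$, so they do not involve the constants in (A2). For $t\leqslant0$ the left-hand side of \eqref{eq:new} is zero. Let $0\leqslant t\leqslant1+T/2$.

First, $R_{p+P}h_1$ is negligible. This follows from \eqref{eq:super} and Lemma \ref{lm:osc}(a), with $\Lambda=\lambda$, $B=e^{il\cdot x}\jap v^{-4}$ and $|\eta|\geqslant\mu_+/2$.

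Next, let $F_t$ solve $\partial_tF_t=\B_tF_t$ with $F_0=f+h_0$. Since $P$ vanishes after time $T$ and $p$ vanishes before, $R_{p+P}F_0(t,\cdot)=R_pF_t(t,\cdot)$. The remainder $F_t-F_0-\Lc_tF_0$ solves the same transport equation as $F_t$, with zero datum and source $\B_t\Lc_tF_0$. The velocity varies by at most $1$ along characteristics, so this remainder is $\lesssim\mu^\sharp A^2\jap v^{-3}$. Furthermore,
\[
F_0+\Lc_tF_0=(f+g)+(\Lc_t-\Lc)b+b+\Lc_tf+\Lc_t(g-\Lc b),
\]
and the last term is $\lesssim\mu^\sharp A\delta\jap v^{-3}$. Up to an error $\lesssim\mu^\sharp A^2=\mu^\sharp\delta^{3/2}$, the value of $R_{p+P}F_0-1-\kappa(p+P)$ at time $t$ is therefore
\[
(D+R_pg)+R_p[(\Lc_t-\Lc)b]+R_pb+(R_p[\Lc_tf]-\kappa P).
\]

The first term is negligible by Lemma \ref{lm:g}. The second one vanishes: for $t\geqslant T/4$ because $\Lc_t=\Lc$, and for $t\leqslant T/4$ by Lemma \ref{lm:echo}(ii). If $t\leqslant T$, we may replace $R_p$ by $R_0$. The third term is then zero, and the fourth one is negligible by Lemma \ref{lm:resp}.

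If $t\geqslant T$, then $P=0$ and we use Lemma \ref{lm:osc}(b) with $\Lambda=\bar\nu$. Both $b$ and $\Lc f$ are superpositions, of total weight $\lesssim\mu^\sharp$, of functions $e^{il\cdot(x+sv)}B$ with $|l|\geqslant\lambda/2$, $s\in[0,T/4]$ and $B$ as in that lemma. For $\Lc f$ this is the definition of $\B_s$, together with (A2) and \eqref{eq:back}. For $b$ it follows from \eqref{eq:super} and Lemma \ref{lm:echo}(iii), with $B=e^{i(\eta-sl)\cdot v}\jap v^{-4}$. Hence the last two terms are $\lesssim\mu^\sharp(\bar\nu/(\lambda T))^m$, which is negligible.
\end{proof}

\section{Limit of the approximate solutions to an exact one}\label{sec:limit}

We now prove Theorem \ref{theo:kin}. Let $\mu_{n+1}=\mu_n^{1.4}$. We shall choose a large number $K$, then a large $\mu_0$, and positive numbers
\begin{equation}\label{eq:K}
\delta_n\leqslant\mu_n^{-K}.
\end{equation}
Let $T_n$, $\lambda_n$ and $P_n$ be the objects attached to $(\mu_n,\delta_n)$ in Section \ref{sec:step}. The approximate solutions will be
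\[
p_n=\varepsilon Q+\sum_{i<n}P_i,\qquad f_n=\bar f+\sum_{i<n}h^i,
\]
where $h^i$ is given by Proposition \ref{prop:step} applied to $(f_i,p_i)$.

\subsection{Uniformity of the constants}

We first check that all the constants can be fixed in advance, independently of $n$, $K$, $\mu_0$, $\varepsilon$ and $\bar f$. Those in \eqref{eq:back}, as well as $c$, are given by Lemma \ref{lm:back}.

We have $\|P_i\|_{C^m}\lesssim\delta_i^{3/4}\lambda_i^m$. Assume \eqref{eq:K} with $K\geqslant20$, and let $\mu_0$ be large and $\varepsilon$ small. Then $p_n$ is a potential of scale $\mu_n$ and $p_{n+1}$ is a potential of scale $\lambda_n$, with constants depending only on $Q$. Also $T_{n+1}\leqslant T_n/16$, and $Q=0$ for $t\leqslant T_0$. So (A1) holds at every step.

This fixes the constants in \eqref{eq:h}. There are $C_0$ and $C_{m,j}$ such that, whenever $h^i$ is defined,
\begin{equation}\label{eq:hi}
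|\partial^\beta h^i|\leqslant C_{m,j}\,\mu_{i+1}^{C_0+m}\,\delta_i^{1/4}\big(1+|v|/\mu_{i+1}^{20}\big)^{-j}\qquad\text{for }|\beta|\leqslant m .
\end{equation}
If $K\geqslant6C_0+4$, then $\sum_i\mu_{i+1}^{C_0}\delta_i^{1/4}\leqslant\sum_i\mu_i^{-1}\leqslant1$. So (A2) holds at every step, with the constants $C_{|\beta|,j}$.

This in turn fixes the constants in \eqref{eq:new}. There are a number $C_1$ and a function $\Omega\geqslant0$, decaying faster than any power, such that the defect of $(f_{n+1},p_{n+1})$ is at most $\mu_n^{C_1}\delta_n^{3/2}+\Omega(\mu_n)$ for $t\leqslant1+T_{n+1}$.

\subsection{Choice of the parameters}

We are thus led to define
\[
\delta_0=\mu_0^{-K},\qquad\delta_{n+1}=\mu_n^{C_1}\delta_n^{3/2}+\Omega(\mu_n).
\]

\begin{lm}\label{lm:delta}
If $K\geqslant10C_1+24$ and $\mu_0$ is large in terms of $K$, then \eqref{eq:K} holds for all $n$. Moreover, for every $K'$ we have $\delta_n\leqslant\mu_n^{-K'}$ when $n$ is large.
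\end{lm}

\begin{proof}
For $K'\geqslant K$ we have $C_1-1.5K'\leqslant-1.4(K'+1)-1$. So $\delta_n\leqslant\mu_n^{-K'}$ implies $\delta_{n+1}\leqslant\mu_{n+1}^{-K'-1}$, as soon as $\mu_n$ is large in terms of $K'$. The first claim follows by induction on $n$, and the second one by induction on $K'$.
\end{proof}

Consequently, all the numbers
\[
S_{m,j}:=C_{m,j}\sum_{n\geqslant0}\mu_{n+1}^{C_0+m+20j}\,\delta_n^{1/4}
\]
are finite. Taking $K$ large and then $\mu_0$ large, we make $S_{0,6}$, $S_{2N,0}$, $\sum_n\|P_n\|_{C^N}$ and $T_0$ as small as we wish. In particular, the rapidly decreasing function
\[
\Psi(v):=\inf_j\big(S_{0,j}\jap v^{-j}\big)^{1/2}
\]
is at most $c\jap v^{-3}$. Only now do we choose the background $\bar f>\Psi$, by Lemma \ref{lm:back}. Finally, we take $\varepsilon>0$ so small that $\varepsilon\|Q\|_{C^N}\leqslant\tau/2$ and that $(\bar f,\varepsilon Q)$ satisfies (A3) with parameters $(\mu_0,\delta_0)$. This is possible since $R_{\varepsilon Q}\bar f\to1$ uniformly as $\varepsilon\to0$. By induction, $(f_n,p_n)$ is an approximate solution with parameters $(\mu_n,\delta_n)$ for all $n$.

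\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{theo:kin}]
By Lemma \ref{lm:delta}, $p_n$ converges in every $C^m$ to a function $p$. By \eqref{eq:hi}, $f_n$ converges in $\Sch$ to a function $\fin$, and
\[
\jap v^j|\partial^\beta(\fin-\bar f)|\leqslant S_{m,j}\qquad\text{for }|\beta|\leqslant m .
\]
We have $R_0f_n=1$ for all $t$, and $|R_{p_n}f_n-1-\kappa p_n|\leqslant\delta_n$ for $t\leqslant1$. Dominated convergence gives (i). The pulses have non-zero gradients and disjoint time supports, which lie in $(0,T_0)$ and accumulate at $0$. This gives (ii), while (iii) holds by construction.

Finally $|\fin-\bar f|\leqslant\Psi^2\leqslant\bar f^2$. The interpolation inequality $\|u\|_{C^m}^2\leqslant C_m\|u\|_{C^0}\|u\|_{C^{2m}}$ on $\T^2$ yields
\[
\|\fin(\cdot,v)-\bar f(v)\|_{C^m}\leqslant(C_mS_{2m,0})^{1/2}\,\bar f(v).
\]
This proves (iv). As $\tau<1$, it also shows that $\fin>0$.
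\end{proof}

\section{Translation into the multiphasic formulation}\label{sec:multi}

We label the phases by their initial velocity, as in \cite{Grenier,Baradat}. Minimality then follows from the usual calibration argument.

\begin{proof}[Proof of Theorem \ref{theo:multi}]
Apply Theorem \ref{theo:kin} with $\kappa=0$, $N=2$ and $\tau$ small. If $d\geqslant3$, multiply $\fin$ by a Gaussian in the additional velocities. Let $\theta$ have density $\alpha\mapsto\int\fin(y,\alpha)\dd y$, and put
\[
\rho_0^\alpha=\frac{\fin(\cdot,\alpha)}{\int\fin(y,\alpha)\dd y}.
\]
Let $q$ be either $0$ or $p$. Denote by $X_t^\alpha(y)$ the solution of $\ddot X=-\nabla q$ with initial position $y$ and initial velocity $\alpha$. For $|t|\leqslant1$, the differential of $X_t^\alpha$ is within $O(\tau)$ of the identity. So $X_t^\alpha$ is a diffeomorphism of $\T^d$, and its derivatives are bounded uniformly in $\alpha$. Define $\rho_t^\alpha$ as the image of $\rho_0^\alpha$ by $X_t^\alpha$, and $\vbf_t^\alpha$ by $\vbf_t^\alpha\circ X_t^\alpha=\dot X_t^\alpha$. Then $\int\rho^\alpha\dd\theta=R_q\fin=1$, so that \eqref{eq:multi} holds with pressure $q$. Properties (i) and (ii) follow from Theorem \ref{theo:kin}. By the method of characteristics, $\vbf^\alpha=\alpha+\nabla\varphi^\alpha$, where $\varphi^\alpha$ is smooth and periodic and
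\begin{equation}\label{eq:HJ}
\partial_t\varphi^\alpha+\tfrac12|\alpha+\nabla\varphi^\alpha|^2=-q,\qquad\varphi_0^\alpha=0 .
\end{equation}

Let $(r^\alpha,\wbf^\alpha)$ be a competitor of finite action. That is, the $r^\alpha$ are weakly continuous curves of probability measures, which solve the continuity equation with velocities $\wbf^\alpha$, average to the Lebesgue measure, and have the same endpoints and fluxes as $(\rho^\alpha,\vbf^\alpha)$. By \eqref{eq:HJ},
\[
\tfrac12|\wbf^\alpha|^2=\tfrac12|\wbf^\alpha-\vbf^\alpha|^2+\alpha\cdot\wbf^\alpha+(\partial_t\varphi^\alpha+\wbf^\alpha\cdot\nabla\varphi^\alpha)+q .
\]
Integrate against $\mathrm dr_t^\alpha\dd t\dd\theta$, which is allowed since $\theta$ has finite moments. The last three terms depend only on the fluxes, the endpoints and the total density respectively. So the action of the competitor exceeds that of $(\rho^\alpha,\vbf^\alpha)$ by the integral of $\frac12|\wbf^\alpha-\vbf^\alpha|^2$. If this integral vanishes, then for $\theta$-a.e.\ $\alpha$ the curve $r^\alpha$ is transported by the smooth field $\vbf^\alpha$, and $r^\alpha=\rho^\alpha$. This proves (iii).

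For smooth solutions, Brenier's computation \cite{Brenier03,Lavenant} is justified. It gives
\[
H'=-\iint\rho^\alpha\Delta\varphi^\alpha\dd x\dd\theta,\qquad
H''=\iint\rho^\alpha\big(|D^2\varphi^\alpha|^2+\Delta q\big)\dd x\dd\theta=\iint\rho^\alpha|D^2\varphi^\alpha|^2\dd x\dd\theta .
\]
If $q=0$, then $\nabla\varphi^\alpha=0$ and $H$ is constant. If $q=p$, then $H'(0)=0$ and $H''\geqslant0$. Suppose that $H'(t)=0$ for some $t>0$. Then $D^2\varphi^\alpha=0$ on $[0,t]$, hence $\nabla\varphi^\alpha=0$ by periodicity, and $\nabla p=0$ on $[0,t]$ by \eqref{eq:HJ}. This contradicts Theorem \ref{theo:kin}(ii). Therefore $H'>0$ on $(0,1]$, which proves (iv).
\end{proof}

\end{document}
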